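\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{exa}[theo]{Example}
\def\C{\mathbb C}\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\F{\mathbb F}
\def\p{\mathfrak p}\def\q{\mathfrak q}\def\D{\mathfrak D}
\def\bP{\mathbf P}\def\bQ{\mathbf Q}\def\bX{\mathbf X}\def\bD{\boldsymbol\Delta}
\begin{document}

\begin{center}
{\LARGE\bf Center conditions: reduction modulo $p$ of differential equations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove a global classification theorem for centers of plane polynomial differential equations of arbitrary degree. If the homogeneous part of highest degree is generic, then an equation with an ordinary center is logarithmic. Here \emph{ordinary} means that a Hasse invariant of the center is non-zero modulo infinitely many primes. The equation is not assumed to be close to an integrable one. The proof shows that an ordinary center forces the $p$-curvature to vanish along an algebraic curve, and then follows this curve to the line at infinity. The tools are Godbillon--Vey sequences with divided powers and monodromy.
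\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Fix $d\ge2$ and consider the polynomial $1$-forms
\[
\omega=P\,dy-Q\,dx,\qquad P,Q\in\C[x,y],\quad \deg P,\ \deg Q\le d .
\]
We identify $\omega$ with the vector field $X=P\partial_x+Q\partial_y$, and write $X_d$, $\omega_d$, $P_d$, $Q_d$ for the homogeneous parts of degree $d$. A singular point is a \emph{center} if the linear part of $X$ is invertible there and $X$ has a local holomorphic first integral with a Morse critical point. The equations with a center have an algebraic closure $\mathcal M(d)$, and the center problem asks for its irreducible components, see \cite{Mo2}. Dulac \cite{Du} found them for $d=2$. For $d=3$ there are conjectural lists \cite{Zo,Bo}. In arbitrary degree the following is known.

\begin{theo}[Ilyashenko \cite{Il}, Movasati \cite{Mo1}, Zare \cite{Za}]
The closure of each of the following families is an irreducible component of $\mathcal M(d)$:
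\begin{enumerate}
\item the family $\mathcal L(d_1,\dots,d_s)$, $\sum d_j=d+1$, of logarithmic forms
\[
f_1\cdots f_s\sum_j\mu_j\frac{df_j}{f_j},\qquad \deg f_j\le d_j,\quad \mu_j\in\C ,
\]
which for $s=1$ is the Hamiltonian family;
\item the family $\mathcal P(a,n)$, $d+1=n(a+1)$, $n\ge2$, of pull-backs of forms of degree $a$ by polynomial maps of degree $n$.
\end{enumerate}
\end{theo}

These results, like those of \cite{GM}, are local. They start from an equation with a known first integral and describe the deformations that keep a center. We go in the opposite direction: we start from a center, with no global information, and construct a first integral.

Put the center at the origin, and let $A_X\subset\C$ be the ring generated by the coefficients of $X$. A \emph{reduction} of $X$ is given by a homomorphism from $A_X$ to a field of characteristic $p>0$ under which the linear part stays invertible. After reduction, the $p$-th iterate $X^p$ is again a vector field. The polynomial
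\[
\Delta:=\omega(X^p)=P\cdot X^p(y)-Q\cdot X^p(x)
\]
defines the \emph{$p$-divisor}. We will see that it vanishes to order at least $p$ at the center.

\begin{defi}
A reduction is \emph{ordinary} if $\Delta$ vanishes to order exactly $p$ at the center. The center is \emph{ordinary} if it has ordinary reductions in infinitely many characteristics.
\end{defi}

For $X=x\partial_x-y\partial_y+\cdots$ with integer coefficients, this means that for infinitely many $p$ the Taylor coefficient of order $p-1$ of one of the two separatrices has $p$ in its denominator (Remark \ref{sep}). If one member of an irreducible family of centers is ordinary, then so is the generic member. The generic member of each non-Hamiltonian family above has an ordinary center (\S3). Our main result is the following.

\begin{theo}\label{main}
For every $d\ge2$ there is a non-empty Zariski open set $U_d$ of homogeneous vector fields of degree $d$ with the following property. If $X_d\in U_d$ and $X$ has an ordinary center, then
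\[
\omega=l_0l_1\cdots l_d\sum_{i=0}^d\lambda_i\frac{dl_i}{l_i}
\]
for polynomials $l_i$ of degree one and constants $\lambda_i$. In particular, $X$ has the first integral $\prod l_i^{\lambda_i}$.
\end{theo}

Nothing is assumed about the terms of degree less than $d$. The genericity can be made explicit, and then one free parameter at infinity is enough. Suppose that $W:=yP_d-xQ_d$ has $d+1$ distinct linear factors. After a linear change of coordinates they are $\ell_0=x$ and $\ell_i=y-u_ix$, $1\le i\le d$. Partial fractions give
\begin{equation}\label{top}
\omega_d=W\sum_{i=0}^d\lambda_i\frac{d\ell_i}{\ell_i},\qquad \sum_{i=0}^d\lambda_i=1 .
\end{equation}
We call the $u_i$ the \emph{directions} and the $\lambda_i$ the \emph{exponents} at infinity.

\begin{theo}\label{explicit}
Suppose that the exponents are transcendental numbers and that one of the following holds:
\begin{enumerate}
\item[(a)] $u_1$ is transcendental over $\Q(u_2,\dots,u_d,\lambda_1,\dots,\lambda_d)$, and $\lambda_1+\lambda_i\notin\Q$ for $2\le i\le d$;
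\item[(b)] $\lambda_1$ is transcendental over $\Q(u_1,\dots,u_d,\lambda_2,\dots,\lambda_d)$.
\end{enumerate}
If $X$ has an ordinary center, then $\omega$ is logarithmic.
\end{theo}

Some hypothesis on $X_d$ is necessary, as the pull-back components show. We do not know whether the word ``ordinary'' can be removed from these theorems. So the center problem for generic $X_d$ is solved here for ordinary centers, and remains open for the others.

The idea of the proof is as follows. For a pull-back, $\Delta$ is divisible by the $p$-th power of the Jacobian of the map, and the tangency centers of \cite{Za} lie on the Jacobian curve. We prove that \emph{every} center with ordinary reduction lies on an algebraic curve $R=0$ such that $R^p$ divides $\Delta$. This curve meets the line at infinity at a root of a polynomial $T$ of degree $d-1$ that depends only on $X_d$. A monodromy argument spreads the information from this one root to all of them, and produces an inverse integrating factor of degree $d+1$.

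We use several ideas from earlier work. The $p$-divisor is studied in \cite{CLLPT,Me,MP}. In particular, Mendson \cite{Me} shows that it is reduced for a generic foliation (if $p\nmid d-1$), and its behavior under pull-back and restriction is described in \cite{MP}. The construction of Godbillon--Vey sequences at a singular point by successive division goes back to Moussu \cite{Mu} and Malgrange \cite{Ma}. The formalism of $p$-curvature is that of Katz \cite{Ka}. Centers over finite fields were explored experimentally by von Bothmer \cite{Bo}.

In \S1 we state the theorem on the curve $R$ and compute $\Delta$ at infinity. In \S2 we prove that theorem and deduce Theorems \ref{main} and \ref{explicit}. In \S3 we give examples and a consequence for limit cycles. The two monodromy statements needed in \S2 are proved in \S4.

\section{Reduction of differential equations}

For derivations $Y,Z$ and an element $f$ of a commutative $\F_p$-algebra, we use the formulas of Jacobson and Hochschild (see \cite[\S5]{Ka}):
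\begin{align}
(Y+Z)^p&=Y^p+Z^p+(\text{a sum of iterated brackets of $Y$ and $Z$}),\label{J}\\
(fY)^p&=f^pY^p+\big((fY)^{p-1}f\big)\,Y,\label{H}\\
(Y+f)^p&=Y^p+f^p+Y^{p-1}(f).\label{K}
\end{align}
In \eqref{K}, functions act by multiplication. Put
\[
\nabla f:=X(f)-f\operatorname{div}X .
\]
For $f\ne0$, the equation $\nabla f=0$ says that $\omega/f$ is closed. Such an $f$ is called an \emph{inverse integrating factor}. Since $X$ commutes with $X^p$, we have $\nabla\Delta=0$.

\begin{theo}\label{fold}
Let $X$ have a center at the origin, and consider any reduction of $X$ to a field $k$ of characteristic $p$.
\begin{enumerate}
\item $\Delta$ vanishes to order at least $p$ at the origin.
\item If the reduction is ordinary, then $\Delta=R^p\Delta'$, where $R,\Delta'\in\bar k[x,y]$, the curve $R=0$ is irreducible and passes smoothly through the origin, and $\Delta'(0)\ne0$.
\end{enumerate}
\end{theo}

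The proof is in \S\ref{prooffold}. It does not use the rest of this section.

\subsection{Ordinary centers}

If $X$ is a specialization of $X'$, then there is a homomorphism $A_{X'}\to A_X$. Hence $X'$ is ordinary whenever $X$ is.

\begin{lem}\label{model}
Let the center of $X$ be ordinary, and let $A\subset\C$ be a finitely generated ring containing $A_X$. For infinitely many $p$ there is a prime $\p\subset A$, minimal over $pA$, modulo which the reduction is ordinary.
\end{lem}

\begin{proof}
By Theorem \ref{fold}(1), if the reduction modulo a prime of $A_X$ is ordinary, then so is the reduction modulo every smaller prime containing $p$. So for infinitely many $p$ there is an ordinary prime $\q$, minimal over $pA_X$. It has height one.

By Chevalley's theorem, the image of $\operatorname{Spec}A$ in $\operatorname{Spec}A_X$ contains a set $\{g\ne0\}$ with $g\neq 0$. Only finitely many primes of height one contain $g$. Hence, for infinitely many $p$, the prime $\q$ is the contraction of a prime of $A$. Take for $\p$ a prime minimal over $pA$ inside the latter. Then $\p\cap A_X=\q$.
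\end{proof}

We may therefore enlarge $A$ by any finite set of numbers, and invert any non-zero element, before choosing $\p$. In particular, being ordinary does not depend on the linear coordinates.

\begin{rem}\label{sep}
Let $X=x\partial_x-y\partial_y+\cdots$, let $y=\sum_{n\ge2}c_nx^n$ be a separatrix, and let $p$ be odd. The $c_n$ with $n<p-1$ are $p$-integral. After subtracting $\sum_{n<p-1}c_nx^n$ from $y$, we have $Q(x,0)=hx^{p-1}+\cdots$ with $h=pc_{p-1}$. Modulo $p$ and the invariant ideal $(x^p,xy,y^2)$,
\[
X(y)=-y+hx^{p-1},\qquad X(x^{p-1})=-x^{p-1},
\]
so $X^p(y)=-y$. It follows that $\Delta(x,0)=-hx^p+\cdots$. The other separatrix gives the coefficient of $y^p$ in the same way. By \eqref{Delta} below, these are the only terms of degree $p$ in $\Delta$. The two coefficients form the Hasse invariant of the center.
\end{rem}

\subsection{The line at infinity}

Assume \eqref{top} and put
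\[
u=\frac yx,\qquad \Pi=\prod_{i=1}^d(u-u_i),\qquad W=c\,x^{d+1}\Pi,\qquad C_i=\frac{X_d(\ell_i)}{\ell_i}.
\]
Then
\begin{equation}\label{cof}
X_d(u)=-\frac W{x^2},\qquad C_i-C_0=\frac{X_d(u)}{u-u_i}\ \ (i\ge1),\qquad \sum_{i=0}^d\lambda_iC_i=0 .
\end{equation}
Let $\nabla_0$ be the operator $\nabla$ of the vector field $X_d$. By \eqref{top}, $\nabla_0W=0$. Together with \eqref{cof}, this gives for every rational function $\varphi(u)$
\begin{equation}\label{nabla}
\nabla_0\big(Wx^{-j}\varphi\big)=-W^2x^{-j-2}\,\delta_j\varphi,\qquad
\delta_j:=\frac d{du}+j\sum_{i=1}^d\frac{\lambda_i}{u-u_i}.
\end{equation}

\begin{lem}\label{log}
Suppose that $W$ is squarefree and that no exponent equals $1/n$ with $1\le n\le d+1$. If $X$ has a polynomial inverse integrating factor $V$ of degree at most $d+1$, then $\omega$ is logarithmic. If moreover the exponents are pairwise distinct, then $\omega$ has the form stated in Theorem \ref{main}.
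\end{lem}

\begin{proof}
Let $V_{\rm top}$ be the highest homogeneous part of $V$. Then $\phi=V_{\rm top}/W$ is a homogeneous first integral of $X_d$, of some degree $e\le0$. So $d\phi/\phi$ is a multiple of $\omega_d/W$, and contraction with the Euler field shows that
\[
\frac{d\phi}{\phi}=e\sum\lambda_i\frac{d\ell_i}{\ell_i}.
\]
Thus the $e\lambda_i$ are integers $\ge-1$ with sum $e$. If $e<0$, one of them is $-1$, which is excluded. Hence we may assume $V_{\rm top}=W$, and $V=f_1\cdots f_s$ is squarefree, with $f_j$ irreducible.

The closed form $\omega/V$ has a constant residue $\mu_j$ along $f_j=0$, so $\omega/V-\sum\mu_jdf_j/f_j$ is a polynomial form. Its product with $V$ has degree at most $d$, so it is zero. Finally, $\lambda_i=\mu_j$ whenever $\ell_i$ divides the highest part of $f_j$. If the exponents are distinct, every $f_j$ therefore has degree one.
\end{proof}

Now consider a reduction to a field $k$ of characteristic $p>2d$ in which $c\ne0$, the $u_i$ are distinct, and no exponent lies in $\F_p$. Put
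\[
m_i=\lambda_i^p-\lambda_i\ne0,\qquad
T(Y)=\sum_{i=1}^dm_i\prod_{\substack{1\le l\le d\\ l\ne i}}(Y-u_l^p),\qquad
\Theta=c^px^{p(d-1)}T(u^p).
\]
Since $\sum_{i=0}^dm_i=0$, the polynomial $T$ has degree $d-1$, with leading coefficient $-m_0$. Also $T(u_i^p)\ne0$. So $\Theta\in k[x^p,y^p]$ is coprime to $W$. By \eqref{K},
\begin{equation}\label{pcurv}
\delta_j^{\,p}=j\sum_{i=1}^d\frac{m_i}{(u-u_i)^p}=j\,\frac{T(u^p)}{\Pi^p}.
\end{equation}

\begin{lem}\label{infinity}
The polynomial $\Delta$ has degree $p(d-1)+d+1$, and its highest part is $\Theta W$. If $R^p$ divides $\Delta$, then every linear factor of the highest part of $R$ is proportional to some $y-rx$ with $T(r^p)=0$.
\end{lem}

\begin{proof}
The degree of $\Delta$ is at most $p(d-1)+d+1$, and its part of this degree is $\omega_d(X_d^p)$. By \eqref{K}, $X_d^p(\ell_i)/\ell_i=C_i^p+X_d^{p-1}(C_i)$. Using \eqref{cof} and $\sum\lambda_i^pC_i^p=0$, we get
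\[
\omega_d(X_d^p)=W\sum_{i=0}^d\lambda_iC_i^p=-W\sum_{i=0}^dm_iC_i^p=-W\sum_{i=1}^dm_i(C_i-C_0)^p=\Theta W .
\]
The last assertion follows because $W$ is squarefree and coprime to $\Theta$.
\end{proof}

\subsection{Twisted de Rham cohomology}\label{derham}

Let $K$ be a field, of any characteristic, containing the $u_i$ and $\lambda_i$. Let $j\geq 1$, and suppose that none of $j\lambda_0,\dots,j\lambda_d$ lies in the prime field. Put
\[
S_K=K[u,1/\Pi],\qquad H_j=S_K/\delta_jS_K,\qquad e_i=\frac1{u-u_i}.
\]
The leading terms of $\delta_j$ at $u_i$ and at infinity are
\begin{equation}\label{lead}
\delta_j(u-u_i)^n=(n+j\lambda_i)(u-u_i)^{n-1}+\cdots,\qquad
\delta_ju^n=(n+j-j\lambda_0)u^{n-1}+\cdots,
\end{equation}
and these coefficients never vanish. So $H_j$ is spanned by $e_1,\dots,e_d$, and the only relation among them is $\sum\lambda_ie_i=0$.

Suppose that $\partial$ is a derivation of $K$ with $\partial u_1=1$ that kills $u_2,\dots,u_d$ and the exponents. Extend it by $\partial u=0$. The Gauss--Manin operator
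\[
\D=\partial-\frac{j\lambda_1}{u-u_1}
\]
commutes with $\delta_j$, and therefore acts on $H_j$.

The next two propositions are proved in \S4.

\begin{prop}\label{galois}
Let $k_0$ be algebraically closed of characteristic $p>d$. Let $u_1,\dots,u_d\in k_0$ be distinct, let $m_2,\dots,m_d\in k_0^*$, and let $m_1=t^p-t$. Let $k'$ be a finite separable extension of $k_0(t)$ that is ramified over fewer than $p$ points of the affine $t$-line. Then $T$ is separable and irreducible over $k'$.
\end{prop}

\begin{prop}\label{poch}
Let $K_0\subset\C$ be a field containing $u_2,\dots,u_d$ and the exponents. Let $u_1$ be transcendental over $K_0$, let $K$ be a finite extension of $K_0(u_1)$, and let $\partial=\partial/\partial u_1$. Suppose that all the exponents, and the sums $\lambda_1+\lambda_i$ for $2\le i\le d$, are irrational. Then, for every $j\ge1$, the only $\D$-stable $K$-subspaces of $H_j$ are $0$ and $H_j$.
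\end{prop}

\section{Godbillon--Vey sequences with divided powers}

Write $s^{[n]}=s^n/n!$. A sequence $\eta_0=\omega,\eta_1,\eta_2,\dots$ of formal $1$-forms in $x,y$ is a \emph{Godbillon--Vey sequence} if
\[
\Omega=ds+\sum_{n\ge0}\eta_ns^{[n]}
\]
satisfies $\Omega\wedge d\Omega=0$. This is equivalent to
\begin{equation}\label{GV}
d\eta_n=\sum_{i=0}^n\binom ni\eta_i\wedge\eta_{n+1-i},\qquad n\ge0 .
\end{equation}
The first integral of a center has unbounded denominators in general. The next lemma shows that a Godbillon--Vey sequence can be found with none.

\begin{lem}\label{integral}
Let $X$ have a center at the origin. Let $A$ be obtained from $A_X$ by inverting the determinant of the linear part. Then $\omega$ has a Godbillon--Vey sequence with coefficients in $A[[x,y]]$.
\end{lem}

\begin{proof}
Write $\omega=g\,dH$, where $H$ is a Morse first integral and $g$ is a unit. The form $g\,d(H+s/g)=ds+\omega-s\,dg/g$ gives a Godbillon--Vey sequence over $\C$.

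Suppose that we have a Godbillon--Vey sequence over $\C$ whose terms $\eta_0,\dots,\eta_n$ are defined over $A$. By \eqref{GV}, the $2$-form $\omega\wedge\eta_{n+1}$ is defined over $A$. It vanishes at the origin because $\omega$ does. Since $(P,Q)=(x,y)$ as ideals of $A[[x,y]]$, there is a form $\eta'$ over $A$ with $\omega\wedge\eta'=\omega\wedge\eta_{n+1}$. As $P$ and $Q$ are coprime, $\eta'=\eta_{n+1}+f\omega$ for some $f\in\C[[x,y]]$.

Substitute $s-fs^{[n+2]}$ for $s$ in $\Omega$, and divide by the coefficient of $ds$. The result is integrable, and its sequence begins with $\eta_0,\dots,\eta_n,\eta'$. Each equation \eqref{GV} involves finitely many terms, so the lemma follows by induction.
\end{proof}

\subsection{Proof of Theorem \ref{fold}}\label{prooffold}

Let $B$ be the ring of divided power series $\sum_{n\ge0}f_ns^{[n]}$ with $f_n\in k[[x,y]]$, where $s^{[i]}s^{[n-i]}=\binom nis^{[n]}$. It is a local ring. It carries the commuting derivations $\partial_x$, $\partial_y$ and $D$, where $D$ is $k[[x,y]]$-linear and $Ds^{[n]}=s^{[n-1]}$. Note that $\partial_x^p=\partial_y^p=0$, whereas $D^p\neq0$. Since $(s^{[n]})^p=0$ for $n\ge1$, we have $f^p=f_0^p$ for all $f\in B$.

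Reduce the sequence of Lemma \ref{integral} and write $\sum\eta_ns^{[n]}=\bP\,dy-\bQ\,dx$, with $\bP,\bQ\in B$. The equations \eqref{GV} say that
\[
Y_1=\partial_x+\bQ D,\qquad Y_2=\partial_y-\bP D
\]
commute. Iterated brackets of $\partial_x$ and $\bQ D$, or of $\partial_y$ and $\bP D$, lie in $BD$. So by \eqref{J} and \eqref{H} there are $a,b\in B$ with
\[
Y_1^p=Q^pD^p+aD,\qquad Y_2^p=-P^pD^p+bD .
\]
Put $\bD=P^pa+Q^pb$. Then
\begin{equation}\label{comb}
P^pY_1^p+Q^pY_2^p=\bD\,D .
\end{equation}

\emph{Step 1: $\bD$ extends $\Delta$.} Let $\bX=\bP Y_1+\bQ Y_2=\bP\partial_x+\bQ\partial_y$. The module $BY_1+BY_2$ is closed under brackets. So \eqref{J}, \eqref{H} and \eqref{comb} give
\[
\bX^p-\bD D=g_1Y_1+g_2Y_2,\qquad g_1,g_2\in B .
\]
Applying this to $x$, $y$ and $s$ gives $g_1=\bX^p(x)$, $g_2=\bX^p(y)$ and $\bD=\bP g_2-\bQ g_1$. Taking the coefficient of $s^{[0]}$, we find
\begin{equation}\label{Delta}
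\Delta=\bD_0=P^pa_0+Q^pb_0 .
\end{equation}
This proves part (1). Since $P,Q$ are local coordinates, it also shows that the reduction is ordinary exactly when $a$ or $b$ is a unit of $B$. We assume that $a$ is a unit. The other case is the same, with $Y_2$ in place of $Y_1$ in Step 2.

\emph{Step 2: the divisor of $\bD$ does not depend on $s$.} Every derivation kills $P^p$ and $Q^p$. So by \eqref{comb}, both $Y_1$ and $Y_2$ commute with $\bD D$, and hence so does $Y_1^p$. The relation $[Y_1^p,\bD D]=0$ reads
\[
Q^pD^p\bD+a\,D\bD-\bD\,Da=0 .
\]
For $f=\bD/a$ this becomes
\begin{equation}\label{key}
Df=-Q^p\,a^{-2}D^p(af).
\end{equation}

Let $J\subset k[[x,y]]$ be the ideal generated by all the coefficients $f_n$ of $f$. The series with all coefficients in $J$ form an ideal of $B$ that is stable under $D$. So the coefficients of the right side of \eqref{key} lie in $Q^pJ$. The coefficients of the left side are $f_1,f_2,\dots$. Therefore
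\[
J=(f_0)+Q^pJ .
\]
As $Q(0)=0$, Nakayama's lemma gives $J=(f_0)$. Hence $f$ is the product of $f_0$ and a series whose coefficient of $s^{[0]}$ is $1$. Since $\Delta=a_0f_0$, we obtain $\bD=\Delta\cdot U$ for a unit $U\in B$.

\emph{Step 3: the multiplicity.} The relations $[Y_i,\bD D]=0$ give $Y_i\bD\in\bD B$. Substituting $\bD=\Delta U$ and taking the coefficient of $s^{[0]}$, we see that $\Delta$ divides $\partial_x\Delta$ and $\partial_y\Delta$ in $k[[x,y]]$. By faithful flatness, the same holds in the local ring of $\bar k[x,y]$ at the origin.

Let $R\in\bar k[x,y]$ be an irreducible factor of $\Delta$ with $R(0)=0$, and let $n$ be its multiplicity. Then $R$ divides $n\,\partial_xR$ and $n\,\partial_yR$. An irreducible polynomial over $\bar k$ has a non-zero partial derivative, so $p$ divides $n$. Since $\Delta$ has order exactly $p$ at the origin, $n=p$, the curve $R=0$ is smooth there, and no other factor vanishes there.\qed

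\subsection{Proof of Theorem \ref{explicit}}

By Lemma \ref{log}, it is enough to find an inverse integrating factor of degree at most $d+1$.

\emph{Choice of a reduction.} Let $K$ be the field generated by the coefficients of $X$, the directions and the exponents. Put $t_1=u_1$ in case (a) and $t_1=\lambda_1$ in case (b). Complete $t_1$ to a transcendence basis $t_1,\dots,t_e$ of $K$, in such a way that the field named in the hypothesis is algebraic over $\Q(t_2,\dots,t_e)$.

Choose a finitely generated ring $A$ with fraction field $K$ that contains all these numbers and the inverses of $c$ and of the $u_i-u_l$, $i\ne l$. Below we add finitely many further elements of $K$ to it. After localizing, we may assume that $A$ is flat over each $\Z[\lambda_i]$, and finite \'etale over $\Z[t_1,\dots,t_e][1/g]$ for some polynomial $g\neq 0$.

Take an ordinary prime $\p$ from Lemma \ref{model}, with $p$ large, and let $k$ be the fraction field of $A/\p$. Then $k$ is finite and separable over $\F_p(t_1,\dots,t_e)$, and unramified outside $g=0$. By going-down, each $\lambda_i$ remains transcendental over $\F_p$. So Lemma \ref{infinity} applies. Let $k_0\subset\bar k$ be the algebraic closure of $\F_p(t_2,\dots,t_e)$. Since $p$ is large, $k_0$ contains the reductions of the generators of the field named in the hypothesis.

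By Theorem \ref{fold} and Lemma \ref{infinity}, there are $R\in\bar k[x,y]$ irreducible and $r\in\bar k$ such that
\begin{equation}\label{root}
R^p\mid\Delta,\qquad (y-rx)\mid R_{\rm top},\qquad T(r^p)=0 ,
\end{equation}
where $R_{\rm top}$ is the highest part of $R$.

\medskip
\emph{Case (b).} Suppose that $\nabla$ is injective on the polynomials of degree at most $d+1$. Include in $A$ the inverse of a non-zero maximal minor of its matrix, so that it remains injective over $\bar k$. Take $p>\deg_{t_1}g$.

Proposition \ref{galois} applies to the compositum $k'=kk_0$. So $T$ has $d-1$ distinct roots, and $\operatorname{Aut}(\bar k/k')$ permutes them transitively. This group fixes $\Delta$. Let $\tilde R$ be the product of the distinct conjugates of $R$, taken up to scalars. Then $\tilde R^p$ divides $\Delta$, and the highest part of $\tilde R$ has $d-1$ distinct linear factors by \eqref{root}. Hence
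\[
\Delta=\tilde R^pV,\qquad V\ne0,\qquad \deg V\le d+1 .
\]
From $\nabla\Delta=0$ we get $\nabla V=0$, a contradiction.

\medskip
\emph{Case (a).} We construct the inverse integrating factor one homogeneous part at a time. Let $1\le j\le2d$, and suppose that we have
\[
V=W+V_1+\dots+V_{j-1}\in K[x,y],\qquad \deg\nabla V\le2d-j,
\]
where $V_i$ is homogeneous of degree $d+1-i$, and is zero if $i>d+1$. For $j=1$ we take $V=W$. Write the part of degree $2d-j$ of $\nabla V$ as
\[
E=-W^2x^{-j-2}\theta(u),\qquad\theta\in S_K .
\]

\emph{Claim: $\theta\in\delta_jS_K$.}

Assume the claim and write $\theta=\delta_j\varphi$. The function $\theta$ has poles of order at most two at the $u_i$, and is $O(u^{-j})$ at infinity. By \eqref{lead}, $\varphi$ has at most simple poles at the $u_i$, and is $O(u^{1-j})$. So $V_j=-Wx^{-j}\varphi$ is a homogeneous polynomial of degree $d+1-j$, and is zero if $j>d+1$. By \eqref{nabla}, $\nabla_0V_j=-E$, so $\deg\nabla(V+V_j)\le2d-j-1$. After $2d$ steps we have an inverse integrating factor.

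To prove the claim, suppose that $\theta\ne0$ in $H_j$. Let $\partial=\partial/\partial t_1$. Proposition \ref{poch}, with $K_0$ the algebraic closure of $\Q(t_2,\dots,t_e)$ in $K$, gives finitely many identities
\begin{equation}\label{span}
e_i=\sum_nc_{in}\D^n\theta+\delta_j\varphi_i,\qquad c_{in}\in K,\quad\varphi_i\in S_K,\quad 1\le i\le d .
\end{equation}
Include their coefficients and those of $V$ in $A$. By \'etaleness, $\partial$ preserves $A$ and $\p$, so it acts on $k$, and \eqref{span} holds over $k$.

We first show that
\begin{equation}\label{vanish}
\delta_j^{\,p-1}\theta\in(u-r)^p\,S_{\bar k}.
\end{equation}
Let $N=p(d-1)+d+1$ and $Z=\Delta-\Theta V$. Denote by $Z_i$ and $\Delta_i$ the parts of degree $N-i$ of $Z$ and $\Delta$. By Lemma \ref{infinity}, $Z_0=0$. Also $\nabla Z=-\Theta\nabla V$, because $\Theta\in k[x^p,y^p]$.

Suppose that the first non-zero $Z_i$ has $i<j$. Comparing degrees gives $\nabla_0Z_i=0$. Write $Z_i=\Theta Wx^{-i}\psi$ with $\psi\in k(u)$. Then $\delta_i\psi=0$ by \eqref{nabla}, and so $\psi=0$ by \eqref{pcurv}. This is a contradiction.

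Thus $Z_i=0$ for $i<j$. Since $Z_j=\Delta_j$, it follows that $\nabla_0\Delta_j=-\Theta E$. Writing $\Delta_j=\Theta Wx^{-j}\psi$, we get $\theta=-\delta_j\psi$. By \eqref{pcurv},
\[
\delta_j^{\,p-1}\theta=-j\,\frac{T(u^p)}{\Pi^p}\,\psi=-j\,\frac{\Delta_j(1,u)}{(c\,\Pi)^{p+1}} .
\]
Now $R^p-R_{\rm top}^p$ has degree at most $p\deg R-p$, and $j<p$. Hence $R_{\rm top}^p$ divides $\Delta_j$. With \eqref{root}, this proves \eqref{vanish}.

Next we show that $\rho=r^p$ is a constant for $\partial$. We have $T=T_0-u_1^pT_1$, where
\[
T_1=\sum_{i\ge2}m_i\prod_{l\ge2,\ l\ne i}(Y-u_l^p),\qquad T_0=m_1\prod_{l\ge2}(Y-u_l^p)+YT_1
\]
are coprime in $k_0[Y]$. So $T$ is irreducible over $k_0(u_1^p)$. It is separable because its degree is less than $p$. Thus $\partial$ extends to $k_1=k(\rho)$. It kills the $m_i$ and the $u_l^p$, hence the coefficients of $T$, and therefore $\partial\rho=0$.

Consider the $k_1$-vector space
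\[
\mathcal N=\{\phi\in S_{k_1}:\ \delta_j^{\,p-1}\phi\in(u^p-\rho)S_{k_1}\}.
\]
It contains $\theta$ by \eqref{vanish}, and it contains $\delta_jS_{k_1}$ by \eqref{pcurv}. It is stable under $\D$, because $\D$ commutes with $\delta_j$ and with multiplication by $u^p-\rho$. By \eqref{span} it contains every $e_i$. So $\mathcal N=S_{k_1}$, by \S\ref{derham}.

Extending scalars, $\delta_j^{\,p-1}\phi$ vanishes at $u=r$ for every $\phi\in S_{\bar k}$. But for $\phi=(u-r)^{p-1}$ its value there is $(p-1)!\ne0$. This contradiction proves the claim and the theorem.\qed

\subsection{Proof of the main theorem}

Let $\mathcal C(d)$ be the set of vector fields of degree at most $d$ with a center at the origin. It is a locally closed algebraic set defined over $\Q$: inside the open set of invertible linear parts, it is cut out by the trace and the focal values. Call one of its finitely many components \emph{dominant} if its image under $X\mapsto X_d$ is Zariski dense in the space of homogeneous fields of degree $d$.

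Let $U_d$ consist of the homogeneous fields such that:
\begin{itemize}
\item they lie outside the closures of the images of the non-dominant components;
\item $W$ is squarefree;
\item the exponents are pairwise distinct and different from $1,\frac12,\dots,\frac1{d+1}$.
\end{itemize}
This set is non-empty and Zariski open.

Let $X_d\in U_d$, and let $X$ have an ordinary center. Translate the center to the origin, which does not change $X_d$. Then $X$ lies in a dominant component $\mathcal Z$. Let $X'\in\mathcal Z(\C)$ be a generic point over $\bar\Q$. It is ordinary, because $X$ is a specialization of it.

The $2d+2$ coefficients of $X'_d$ are algebraically independent. They are determined by a scale factor, $d+1$ slopes and $d$ exponents, so these numbers are algebraically independent too. After a linear change sending one slope to infinity, $X'$ satisfies hypothesis (b) of Theorem \ref{explicit}.

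Thus $X'$ has an inverse integrating factor of degree at most $d+1$. This is a Zariski closed condition defined over $\Q$, so it holds on all of $\mathcal Z$, and in particular for $X$. Lemma \ref{log} now gives Theorem \ref{main}.\qed

\section{Examples and limit cycles}

\begin{exa}\label{LV}
Let $\omega=V\sum\mu_jdf_j/f_j$ with $V=\prod f_j$, and put $C_j=X(f_j)/f_j$. The computation of Lemma \ref{infinity} gives
\[
\Delta=V\Big(\sum_j\mu_j^{1/p}C_j\Big)^p .
\]
Take the three lines $x$, $y$, $1-x-y$ and $\mu=(1,1,\sqrt2)$. This quadratic Lotka--Volterra equation has a center off the lines. The $C_j$ have degree one and vanish at the center. The only linear relation among them is $\sum\mu_jC_j=0$. So the reduction is ordinary for all large $p$ with $\sqrt2\notin\F_p$.
\end{exa}

\begin{exa}\label{pull}
If $\omega=F^*\tilde\omega$, then \eqref{H} gives $\Delta=(\operatorname{Jac}F)^p\cdot\tilde\Delta\circ F$. Take $F=(x,y^2)$ and $\tilde\omega=dy+(x-y)dx$, for which $\tilde\Delta=y-x-1$. Then
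\[
\omega=2y\,dy+(x-y^2)\,dx,\qquad \Delta=(2y)^p(y^2-x-1).
\]
The center at the origin is ordinary in every odd characteristic.
\end{exa}

The first example lies in $\mathcal L(d_1,\dots,d_s)$ whenever $s\ge3$. The second lies in every $\mathcal P(a,n)$ with $a\geq 1$. It is also the limit, as $\epsilon\to0$, of the logarithmic forms $(1+\epsilon x)df-f\,dx$ with $f=y^2-x-1$. So it lies in the closure of $\mathcal L(d_1,d_2)$. In each case the center persists under perturbation inside the family. Hence the generic member of each of these families has an ordinary center.

The proof of Theorem \ref{main} also gives a statement with no reference to primes.

\begin{coro}
Let $\mathcal Z$ be a dominant component of $\mathcal C(d)$ that contains one of the two quadratic centers above. Then $\mathcal Z$ lies in the closure of $\mathcal L(1,\dots,1)$.
\end{coro}

\begin{proof}
The generic point of $\mathcal Z$ is ordinary, and its part of degree $d$ belongs to $U_d$.
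\end{proof}

\begin{coro}
A real vector field with $X_d\in U_d$ and an ordinary center has no limit cycle.
\end{coro}

\begin{proof}
The real and imaginary parts of $l_0\cdots l_d$ are real solutions of $\nabla V=0$. Every limit cycle lies in the zero set of every such solution \cite{GLV}. So a limit cycle would lie in a finite union of lines, which is impossible.
\end{proof}

\section{Monodromy at infinity}

\subsection{Moving an exponent}

\begin{proof}[Proof of Proposition \ref{galois}]
The roots of $T$ are the solutions of $\gamma(Y)=m_1$, where
\[
\gamma(Y)=-(Y-u_1^p)\sum_{i\ge2}\frac{m_i}{Y-u_i^p}.
\]
The function $\gamma$ has degree $d-1<p$, and it has $d-1$ simple poles. So $T$ is irreducible and separable over $k_0(m_1)$. Its splitting field $L$ is unramified over $m_1=\infty$, and has degree prime to $p$.

Let $M=L\cap k'$. It is enough to show that $M=k_0(m_1)$. Indeed, $\operatorname{Gal}(Lk'/k')$ then equals $\operatorname{Gal}(L/k_0(m_1))$, which is transitive on the roots.

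Suppose that $M\neq k_0(m_1)$. The projective line has no non-trivial connected unramified cover. So $M$ is ramified over some point $m_1=v$, and $v$ is finite. The extension $k_0(t)/k_0(m_1)$ is Galois of degree $p$ and is unramified over $v$. It is linearly disjoint from $M$, since the degrees are coprime.

Hence $M(t)/k_0(t)$ is ramified over a root of $t^p-t=v$. By the action of $\operatorname{Gal}(M(t)/M)=\Z/p$, it is ramified over all $p$ roots. Since $M(t)\subset k'$, this contradicts the hypothesis on $k'$.
\end{proof}

\subsection{Moving a direction}

\begin{proof}[Proof of Proposition \ref{poch}]
Put $\alpha_i=j\lambda_i$ and $z=u_1$. In the basis $e_2,\dots,e_d$ of $H_j$ we have
\[
\D e_i=-\alpha_1\frac{e_1-e_i}{z-u_i}=\frac1{z-u_i}\Big(\alpha_1e_i+\sum_{l=2}^d\alpha_le_l\Big).
\]
This is the Jordan--Pochhammer system, satisfied by the periods
\[
\oint(u-z)^{\alpha_1}\prod_{l\ge2}(u-u_l)^{\alpha_l}\,\frac{du}{u-u_i}.
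\]
We use the classical theorem that its monodromy is irreducible when none of the numbers $\alpha_1,\dots,\alpha_d$, $\alpha_1+\dots+\alpha_d$ is an integer; see \cite{TB}, or \cite{DR}, where the system appears as a middle convolution of a system of rank one. The condition holds because $\alpha_1+\dots+\alpha_d=j-j\lambda_0$ and the exponents are irrational.

The monodromy group is generated by the local monodromies $M_i$ at $z=u_i$, $2\le i\le d$. The residue at $u_i$ has rank one and trace $\alpha_1+\alpha_i\notin\Q$. So $M_i$ is a diagonalizable complex reflection whose non-trivial eigenvalue is not a root of unity. In particular, $M_i$ is a polynomial in $M_i^n$ for every $n\ge1$.

Embed $K$, over $K_0(z)$, in a finite extension of $\C(z)$. A $\D$-stable subspace of $H_j$ then defines a subconnection on a finite branched cover of the $z$-line. This gives a subspace of the same dimension in the monodromy representation, invariant under a subgroup of finite index. That subspace is invariant under a positive power of each $M_i$, and hence under each $M_i$. By irreducibility it is zero or the whole space.
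\end{proof}

\end{document}
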